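\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Stopped Walks and Multiplicity]{Stopped Walks and Second Eigenvalue Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\em Abstract:} We use stopped walks and the Fej\'er kernel to bound eigenvalue multiplicities. The second eigenvalue of a connected $n$-vertex graph of bounded degree has multiplicity $O(n/\log n)$, for any positive edge weights. The first non-zero eigenvalue of a closed hyperbolic surface of genus $g$ has multiplicity $O(g/\log g)$, with no assumption on the injectivity radius. The bound for graphs also counts the adjacency eigenvalues within $1/n$ of the second, and in that form it is sharp.
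\medskip

\section{Introduction}
This note constructs a kernel loosely resembling one that Brooks and Lindenstrauss \cite{BL} devised for Quantum Unique Ergodicity, and applies it to the multiplicity of eigenvalues at the edge of the spectrum.

We begin with graphs. Let $G$ be a connected graph with $n$ vertices and degrees at most $\Delta$, where $n,\Delta\geq2$. A {\bf weighted adjacency matrix} of $G$ is a real symmetric matrix $A$ whose off-diagonal entries are positive on the edges of $G$ and zero elsewhere; the diagonal is arbitrary. Examples are the usual adjacency matrix, the normalized one, and the negative of any Schr\"odinger operator on $G$. List the eigenvalues of $A$ with multiplicity as $\lambda_1>\lambda_2\geq\cdots\geq\lambda_n$.

\begin{Theorem}\label{main}
For every weighted adjacency matrix of $G$ and every $k\geq2$, the multiplicity of $\lambda_k$ is at most
$$34\,k\,\frac{n\log\Delta}{\log n}.$$
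\end{Theorem}

Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} proved the bound $O_{\Delta,k}(n/\log\log n)$ for the usual adjacency matrix, as the main step in their solution of the equiangular lines problem, and asked how far it can be improved. For the normalized adjacency matrix, McKenzie, Rasmussen and Srivastava \cite{MRS} obtained $n/(\log n)^{1/5-o(1)}$ when $k=2$ and $\Delta$ is fixed. Balla and Buci\'c \cite{BB} gave improvements for growing degree. For general graphs of bounded degree we know of no earlier improvement on $n/\log\log n$. Indeed, Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} showed that the trace argument of \cite{JTYZZ} cannot give one: it counts all eigenvalues within about $1/\log n$ of $\lambda_2$, and there can be $n/\log\log n$ of these.

Let $N_\alpha(d)$ be the maximal number of lines in $\mathbb{R}^d$ with common angle $\arccos\alpha$. The one case in which \cite{JTYZZ} does not determine $N_\alpha(d)$ for large $d$ is the following, where the error term was $O_\alpha(d/\log\log d)$.

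\begin{Corollary}\label{lines}
Let $0<\alpha<1$, and suppose that $(1-\alpha)/2\alpha$ is not the spectral radius of a finite graph. Then $N_\alpha(d)\leq d+O_\alpha(d/\log d)$.
\end{Corollary}

The constant in Theorem~\ref{main} does not depend on the weights. The same feature of the proof lets us treat surfaces with very short geodesics.

\begin{Theorem}\label{surface}
There is an absolute constant $C$ such that, on every closed connected hyperbolic surface of genus $g$, the first non-zero eigenvalue of the Laplacian has multiplicity at most $Cg/\log g$.
\end{Theorem}

Colin de Verdi\`ere's conjecture \cite{CdV} predicts that the maximal multiplicity has order $\sqrt g$, and hyperbolic surfaces attaining this order were constructed in \cite{CC}. The upper bounds known to us for all hyperbolic surfaces are linear in $g$; see Besson \cite{Bes}, S\'evennec \cite{Sev}, and Fortier Bourque and Petri \cite{FP}. Letrouit and Machado \cite{LM} obtained $O(g/\log\log g)$ when the injectivity radius is bounded below, allowing variable negative curvature. He, Wu and Zhang \cite{HWZ} obtained a sublinear bound when the number of short closed geodesics is $o(g)$. Theorem~\ref{surface} gives a sublinear bound for all hyperbolic surfaces.

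We do not determine the largest exact multiplicity in either setting. For graphs, the best lower bound we know has order $\sqrt{n/\log n}$ \cite{HSZZ}. For approximate multiplicity, however, we get the correct order at every scale down to $1/n$.

\begin{Theorem}\label{window}
Fix $\Delta\geq3$, and let $1/n\leq\epsilon\leq1/2$. Among connected $n$-vertex graphs with degrees at most $\Delta$, the maximal number of eigenvalues of the usual adjacency matrix in $[\lambda_2-\epsilon,\lambda_2]$ is $\Theta_\Delta\big(n/\log(1/\epsilon)\big)$.
\end{Theorem}

In \cite{BL}, propagators at many different times are combined into one kernel with bounded range and small matrix coefficients. The positivity of the Fej\'er kernel keeps its spectrum above $-1$ while one chosen eigenvalue is large, and a correlation is then estimated both geometrically and spectrally. Our argument has a similar outline, with two main differences. First, we measure time by the number of \emph{distinct} vertices that a walk has visited. A walk can linger for an exponentially long time near a few vertices, which is the source of the second logarithm in \cite{JTYZZ}, and our clock does not count this time. Second, the resulting kernel is not self-adjoint and may have huge non-real eigenvalues. We use the Fej\'er kernel to make the Perron eigenvalue absorb them. The removal of a few exceptional balls before taking a trace comes from \cite{JTYZZ}, and the role of the number of distinct vertices in a closed walk was brought out in \cite{MRS}.

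\section{The Exploration Lemma}

Let $\Omega$ be a finite set with counting measure, or a closed surface with its area measure. Let $W(x,y)$ be a bounded, symmetric, non-negative Borel kernel on $\Omega$, and put $M=I-W$ on $L^2(\Omega)$. We are given a finite partition of $\Omega$ into {\bf pieces}, and a graph on the set of pieces, such that $W(x,y)=0$ unless $x$ and $y$ lie in equal or adjacent pieces. A {\bf ball} of radius $R$ is the union of the pieces within distance $R$ of a given piece in this graph.

For $B\subset\Omega$ write $W_B=1_BW1_B$, and call $B$ {\bf subcritical} if $\|W_B\|<1$. Subsets of subcritical sets are subcritical. For such $B$ the function
$$\phi_B=\sum_{t\geq0}W_B^t1_B$$
is bounded, is at least $1$ on $B$, and satisfies $W_B\phi_B\leq\phi_B$. Hence
\begin{equation}\label{doob}
p_B(x,y)=W(x,y)\,\phi_B(y)/\phi_B(x)\qquad(x,y\in B)
\end{equation}
is the transition density of a Markov chain on $B$, which may be killed at each step. This is the usual Doob transform.

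\begin{Lemma}\label{operator}
Let $R\geq1$ be an integer, and suppose that all balls of radius $R$ are subcritical. There is a bounded self-adjoint operator $T$ such that $H=I-TM$ has a bounded non-negative kernel with the following properties.
\begin{itemize}
\item $H(x,y)=0$ unless $y$ lies in the ball of radius $R$ about the piece of $x$, and $W(y',y)>0$ for some $y'$ outside the piece of $y$.
\item If a subcritical set $B$ contains that ball, then the function $\widetilde H(x,y)=H(x,y)\phi_B(y)/\phi_B(x)$ satisfies
\begin{equation}\label{small}
\int\widetilde H(x,y)\,dy\leq1,\qquad\int_P\widetilde H(x,y)\,dy\leq\frac1R\quad\text{for each piece }P.
\end{equation}
\end{itemize}
\end{Lemma}

\begin{proof}
For a sequence of pieces $\omega=(P_0,\ldots,P_t)$, with $t\geq0$, let $|\omega|$ be the number of distinct pieces in it, and put
$$W_\omega=1_{P_0}W1_{P_1}W\cdots W1_{P_t}.$$
Take the triangular weight $\chi(s)=\max\big(0,1-\frac{s-1}{R}\big)$, and define
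$$T=\sum_\omega\chi(|\omega|)\,W_\omega .$$
If $|\omega|\leq R+1$ and $W_\omega\neq0$, then $\omega$ stays in the ball $B_0$ of radius $R$ about $P_0$. So for fixed $P_0$ and $t$, the sum of all such $W_\omega$ is dominated by $W_{B_0}^t$. For $t\geq2$ the kernel of $W_{B_0}^t$ is bounded by a constant times $\|W_{B_0}\|^{t-2}$, and the series converges. Reversing sequences shows that $T$ is self-adjoint.

The terms with $t=0$ add up to $I$. Writing $\omega^-$ for $\omega$ without its last entry, we get
$$H=I-T+TW=\sum_{\omega:\ t\geq1}\big(\chi(|\omega^-|)-\chi(|\omega|)\big)\,W_\omega .$$
The coefficient is $1/R$ if $P_t$ does not occur in $\omega^-$ and $|\omega|\leq R+1$. Otherwise it is $0$. This gives the first property.

Conjugating by $\phi_B$ replaces $W$ by $p_B$ in each term. Thus
\begin{equation}\label{chain}
\widetilde H(x,\cdot)=\frac1R\sum_{i=1}^R h_i(x,\cdot),
\end{equation}
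where $h_i(x,\cdot)$ is the sub-probability density of the point at which the chain \eqref{doob}, started at $x$, enters its $i$-th new piece. The starting piece does not count as new. Each $h_i$ has mass at most $1$, and a given piece is new at most once. This proves \eqref{small}.
\end{proof}

Clearly $H$ fixes every vector in $\ker M$. If its spectrum were real, the trace of any even power would bound $\dim\ker M$. The next lemma shows that some small even power still does. It combines Pontryagin's bound for the non-real spectrum in an indefinite inner product with the use of the Fej\'er kernel that is familiar from power sums (see \cite[Chapter 5]{Mon}).

\begin{Lemma}\label{fejer}
Suppose in addition that $M$ has at most $\kappa\geq1$ negative eigenvalues, counted with multiplicity. Then for some even $j$ with $2\leq j\leq4\kappa$ we have
$$\tr H^j\geq\dim\ker M-1 .$$
\end{Lemma}

\begin{proof}
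We may assume $\ker M\neq0$. The operator $H$ is Hilbert--Schmidt. By Lidskii's theorem, $\tr H^j$ is for $j\geq2$ the sum of the $j$-th powers of its eigenvalues, with algebraic multiplicity.

Put $[u,v]=\langle Mu,v\rangle$. Since $MH=M-MTM$ is self-adjoint, we have $[Hu,v]=[u,Hv]$. Generalized eigenvectors with eigenvalues $\mu$ and $\mu'$ are therefore orthogonal for this form whenever $\mu\neq\overline{\mu'}$. So the form vanishes on the span $V$ of the generalized eigenvectors with eigenvalue in the open upper half-plane. If $\dim V>\kappa$, some non-zero $v\in V$ is orthogonal in $L^2$ to all negative eigenvectors of $M$. Then $[v,v]=0$ forces $Mv=0$, so $Hv=v$, which is impossible in $V$. As $H$ is real, it has at most $2\kappa$ non-real eigenvalues $\mu_1,\ldots,\mu_a$.

Since $H$ is compact and has a non-negative kernel, its spectral radius $\beta\geq1$ is an eigenvalue, by the Perron--Frobenius or Krein--Rutman theorem. Consider
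$$F(z)=\sum_{l=1}^{2\kappa}2\Big(1-\frac l{2\kappa+1}\Big)z^l .$$
On the unit circle $1+\RE F$ is a Fej\'er kernel, so $\RE F\geq-1$ on the closed unit disc. Also $F(1)=2\kappa$. With $z_i=(\mu_i/\beta)^2$ we obtain
$$F(1)+\sum_{i=1}^a\RE F(z_i)\geq0 .$$
The coefficients of $F$ are positive, so for some $l\leq2\kappa$ we have
$$\beta^{2l}+\sum_{i=1}^a\RE\mu_i^{2l}\geq0.$$
The remaining eigenvalues are real, and at least $\dim\ker M-1$ of them equal $1$. Take $j=2l$.
\end{proof}

\section{Proof of the Main Result}\label{graphs}

Add a multiple of the identity to $A$, so that its entries are non-negative and $\lambda_k>0$. Put $W=A/\lambda_k$, and take the pieces to be single vertices. Then $M$ has at most $\kappa=k-1$ negative eigenvalues, and the multiplicity of $\lambda_k$ is $m=\dim\ker M$. Write $B(x,L)$ for a ball in $G$; it has at most $\Delta^{L+1}$ vertices.

\begin{Lemma}\label{delete}
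If $\Delta^{L+1}<n$, there is a set $E$ of at most $\kappa\Delta^{2L+4}$ vertices such that, for every $x\notin E$, we have $\|W_{B(x,L+1)}\|\leq1$ and $B(x,L)$ is subcritical.
\end{Lemma}

\begin{proof}
Call $x$ bad if $\|W_{B(x,L+1)}\|>1$. Take a maximal set of bad vertices at mutual distances at least $2L+4$. Their balls of radius $L+1$ are disjoint and have no edges between them, and each supports a vector $u$ with $\langle Mu,u\rangle<0$. So there are at most $\kappa$ of them. Let $E$ be the union of their balls of radius $2L+3$, which contains every bad vertex.

For $x\notin E$, the ball $B(x,L)$ is not all of $G$, so it is a proper subset of the connected set $B(x,L+1)$. By Perron--Frobenius its norm is strictly smaller.
\end{proof}

\noindent
{\em Proof of Theorem~\ref{main}:} Let $R=\lfloor\log n/(16k\log\Delta)\rfloor$. If $R=0$ the asserted bound exceeds $n$, so assume $R\geq1$. Apply Lemma~\ref{delete} with $L=4\kappa R$. Since $2L+4\leq8kR$, we have $|E|\leq\kappa\sqrt n$.

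Let $M'$ be the principal submatrix of $M$ on $G-E$. It has at most $\kappa$ negative eigenvalues. Vectors of $\ker M$ that vanish on $E$ lie in its kernel, so $\dim\ker M'\geq m-|E|$. All balls of radius $L$ in $G-E$ are subcritical. Let $H$ be the kernel given by Lemma~\ref{operator} on $G-E$, and let $j\leq4\kappa$ be given by Lemma~\ref{fejer}.

We now estimate $\tr H^j$ geometrically. Fix $x$, and let $B$ be the ball of radius $jR$ about $x$ in $G-E$. Along a closed path the factors $\phi_B$ cancel, so
$$H^j(x,x)=\sum_{x_1,\ldots,x_{j-1}}\widetilde H(x,x_1)\widetilde H(x_1,x_2)\cdots\widetilde H(x_{j-1},x).$$
Every $x_i$ that contributes is within distance $(j-1)R$ of $x$, so \eqref{small} applies to each factor. The last factor is at most $1/R$, and the others have row sums at most $1$. Therefore
\begin{equation}\label{trace}
\tr H^j\leq n/R .
\end{equation}

Comparing \eqref{trace} with Lemma~\ref{fejer}, we find
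$$m\leq\frac nR+|E|+1\leq32k\,\frac{n\log\Delta}{\log n}+k\sqrt n .$$
The last term is at most $2kn\log\Delta/\log n$, since $\log n\leq\sqrt n$ and $\Delta\geq2$. \qed

\medskip
\noindent
{\em Proof of Corollary~\ref{lines}:} We follow \cite{JTYZZ}. Given $N$ such lines, by \cite[Theorem 2.1]{JTYZZ} one can choose unit vectors along them so that the graph of pairs with inner product $-\alpha$ has degrees $O_\alpha(1)$. Let $A$ be its adjacency matrix, $J$ the all-ones matrix, and $\lambda=(1-\alpha)/2\alpha$. The Gram matrix $2\alpha(\lambda I-A+J/2)$ is positive semi-definite of rank at most $d$. Hence $A$ has at most one eigenvalue above $\lambda$, and $N\leq d+1+\dim\ker(\lambda I-A)$.

No component has spectral radius $\lambda$. So at most one component has $\lambda$ as an eigenvalue, and there it is the second largest. Theorem~\ref{main} gives $N\leq d+O_\alpha(N/\log N)$, and the claim follows. \qed

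\section{Hyperbolic Surfaces}

Let $X=\Gamma\backslash\mathbb{H}$ be a closed hyperbolic surface of genus $g$. Let $\Lambda$ be the first non-zero eigenvalue of its Laplacian, and $m$ the multiplicity. The Yang--Yau inequality \cite{YY} gives $\Lambda\leq2(g+1)/(g-1)\leq6$. Fix a sufficiently small absolute constant $r>0$; implied constants may depend on $r$.

Let $K$ be the operator that averages over open discs of radius $r$ in $\mathbb{H}$. It has a bounded symmetric kernel on $X$. If $f$ is a Laplace eigenfunction with eigenvalue $\lambda=\frac14+s^2$ on the disc of radius $r$ about $x$, then $Kf(x)=h(\lambda)f(x)$, where $h$ is the Selberg transform
$$h(\lambda)=c_r\int_{-r}^r\sqrt{\cosh r-\cosh u}\,\cos(su)\,du,\qquad h(0)=1.$$
The square root decreases with $|u|$, so $h$ is a positive mixture of the functions $\sin(st)/st$ with $0<t\leq r$. Each of these decreases strictly with $\lambda\geq0$ until $st=\pi$, is at most $1/\pi$ afterwards, and exceeds $1/2$ at $\lambda=\Lambda$. Hence
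\begin{equation}\label{mono}
\tfrac12\leq h(\Lambda)<1,\qquad h(\lambda)<h(\Lambda)\quad\text{for all }\lambda>\Lambda .
\end{equation}
Set $W=K/h(\Lambda)$. Then $\ker M$ is the $\Lambda$-eigenspace, and $M$ has exactly one negative eigenvalue, belonging to the constants.

\begin{Lemma}\label{criteria}
A Borel set $S\subset X$ is subcritical in each of the following cases.
\begin{itemize}
\item The closed $r$-neighborhood of $S$ lies in a smooth domain whose first Dirichlet eigenvalue exceeds $\Lambda$.
\item $S$ is at distance at least $r$ from a set that is not subcritical.
\end{itemize}
\end{Lemma}

\begin{proof}
In the first case, let $\phi>0$ be the Dirichlet ground state. By \eqref{mono}, $W\phi=\theta\phi$ on $S$ for some $\theta<1$. Schur's test gives $\|W_S\|\leq\theta$.

In the second case, suppose that neither $S$ nor the other set $S'$ is subcritical. Each supports a non-zero function $u$ with $\langle Mu,u\rangle\leq0$, and $M$ has no matrix coefficients between the two sets. Some non-zero combination $f$ of these functions has mean zero, and $\langle Mf,f\rangle\leq0$. Thus $f\in\ker M$, so $f$ is real-analytic. But $f$ vanishes on the non-empty open set where the distance to $S$ lies in $(0,r)$, a contradiction.
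\end{proof}

Take a maximal $r$-separated subset of $X$, and call its points {\bf centers}. Partition $X$ into the corresponding Voronoi {\bf cells}. Each cell is within distance $r$ of its center. Lifting to $\mathbb{H}$ shows that a set of diameter at most $10r$ contains $O(1)$ centers.

Our pieces will be unions of cells. Two pieces are adjacent if their distance is less than $r$. A {\bf gate} is a cell at distance less than $r$ from a piece other than its own.

\begin{Lemma}\label{gates}
Suppose that such a partition has $N$ gates, and that all of its balls of radius $4R$ are subcritical. Then $m\leq1+O(N/R)$.
\end{Lemma}

\begin{proof}
Let $H$ be as in Lemma~\ref{operator}. By Lemma~\ref{fejer} with $\kappa=1$, it suffices to bound $\tr H^j=\int H^j(z,z)\,dz$ for $j\in\{2,4\}$. The integrand vanishes outside the gates. Fix a gate $Q$, with center $z_0$, in a piece $P$. Let $B$ be the ball of radius $4R$ about $P$, and let $\phi=\phi_B$.

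We first dominate one step of the chain, uniformly over starting points $z\in Q$. Let $D(x)$ be the number of lifts of $x$ at distance less than $2r$ from a fixed lift of $z_0$. Then $W(z,x)\lesssim D(x)$. The fourfold convolution of the averaging kernel on $\mathbb{H}$ is bounded below at distances up to $3r$, so $W^4(z,x)\gtrsim D(x)$. Four steps from $Q$ stay in $B$, and therefore
$$\phi(z)\geq(W^4\phi)(z)\gtrsim\int D\phi .$$
It follows that $p_B(z,x)\leq q(x)$ for all $z\in Q$, where $q$ is a multiple of $D\phi$ with $\int q\lesssim1$. We may restrict $q$ to $P$ and the pieces adjacent to it.

In \eqref{chain}, everything after the first step depends on $z$ only through its piece $P$, and carries total mass at most $1$. Replacing the first step by $q$ gives a measure $\nu$ of mass $O(1)$, supported in the ball of radius $R$ about $P$, with
$$\widetilde H(z,y)\,dy\leq d\nu(y)\qquad\text{for all }z\in Q.$$
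Now apply \eqref{small} to the other $j-1$ factors:
$$\int_QH^j(z,z)\,dz\leq\int\Big(\int_Q\widetilde H^{\,j-1}(y,z)\,dz\Big)d\nu(y)\lesssim\frac1R .$$
Summing over the gates proves the lemma.
\end{proof}

To construct a partition with $O(g)$ gates we use the collar theorem \cite[\S4.1]{Bus}. There are at most $3g-3$ simple closed geodesics of length $\ell\leq2\operatorname{arcsinh}1$. They have disjoint embedded collars, with metric $d\rho^2+\ell^2\cosh^2\rho\,d\theta^2$ for $\theta\in\mathbb{R}/\mathbb{Z}$, and each collar contains the region $\ell\cosh\rho\leq2$. Every point $x$ with $\inj(x)\leq\operatorname{arcsinh}1$ lies in such a collar, where $\sinh\inj(x)=\sinh(\ell/2)\cosh\rho$.

For each such geodesic with $\ell<r$, let $Y=\{|\rho|\leq w\}$, where $\ell\cosh w=r$. The collar contains the $1$-neighborhood of $Y$. Cut $[-w,w]$ into $108$ equal intervals. For each interval, merge the cells whose centers have $\rho$-coordinate in it into one piece, which we call a {\bf slab}. Every other cell is a piece by itself. Call this partition $\mathcal P$.

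Centers outside the sets $Y$ have injectivity radius at least $r/3$, so by area there are $O(g)$ of them. A gate of a slab has its center within $3r$ of an end of the corresponding interval. The circles $\rho=\text{const}$ in $Y$ have length at most $r$, so each slab has $O(1)$ gates. Thus $\mathcal P$ has $O(g)$ gates, and the degrees of its graph are bounded by an absolute constant $\Delta_0\geq2$.

\begin{Lemma}\label{base}
Every ball $S$ of radius $4$ for $\mathcal P$ is subcritical.
\end{Lemma}

\begin{proof}
We use the first case of Lemma~\ref{criteria}. On a strip $\{\rho\in I\}$ in a collar, the Dirichlet ground state depends only on $\rho$. Multiplying by $\sqrt{\cosh\rho}$ turns the radial Laplacian into
$$-\frac{d^2}{d\rho^2}+\frac14+\frac1{4\cosh^2\rho}.$$
So the first Dirichlet eigenvalue of the strip is at least $\frac14+\pi^2/|I|^2$, which exceeds $\Lambda$ if $|I|\leq1$. Applying the min-max principle to the two strips $w/2<\pm\rho<w$ of any $Y$, we also get
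\begin{equation}\label{collar}
\Lambda\leq\frac14+\frac{4\pi^2}{w^2}+\frac1{4\cosh^2(w/2)}\leq\frac14+\frac{41}{w^2}.
\end{equation}

Suppose first that $S$ contains no slab. Then $S$ is within distance $13r$ of a center $z_0$. If $\inj(z_0)>15r$, use the disc of radius $15r$ about $z_0$, whose Dirichlet eigenvalue exceeds $6$. Otherwise $z_0$ lies in a collar, at a point where $\ell\cosh\rho\leq31r$, and we use the strip $|\rho-\rho(z_0)|<15r$.

Now suppose that $S$ contains a slab of some $Y$. Any two pieces of $S$ are joined by a chain of at most $9$ pieces of $S$. Hence $S$ is within distance $25r$ of $Y$, and contains no slab of another collar. On each piece $\rho$ varies by at most $w/54+2r$. So the closed $r$-neighborhood of $S$ lies in a strip with
$$|I|\leq w/6+30r\leq\max(w/3,1).$$
If $|I|\leq1$ we are done. Otherwise the Dirichlet eigenvalue is at least $\frac14+9\pi^2/w^2$, which exceeds $\Lambda$ by \eqref{collar}.
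\end{proof}

\noindent
{\em Proof of Theorem~\ref{surface}:} Lemmas~\ref{gates} and \ref{base} give $m\lesssim g$. So we may assume that $g$ is large enough for $R=\lfloor\log g/(8\log\Delta_0)\rfloor$ to be positive. If all balls of radius $4R$ for $\mathcal P$ are subcritical, Lemma~\ref{gates} gives $m\lesssim g/\log g$.

Otherwise, the ball of radius $4R$ about some piece $P_0$ is not subcritical. By the second case of Lemma~\ref{criteria}, the union $U$ of the pieces at distance at least $4R+2$ from $P_0$ is subcritical. Form a new partition by merging all pieces at distance at least $4R+10$ from $P_0$, if there are any, into one piece $U'$.

Consider a ball of radius $4$ for the new partition. If it contains $U'$, then all its pieces are within distance $8$ of $U'$, so it lies in $U$. If not, it lies in a ball of radius $4$ for $\mathcal P$. Either way it is subcritical. The gates of the new partition are gates of $\mathcal P$ in pieces within distance $4R+10$ of $P_0$, so there are $O(\Delta_0^{4R})=O(\sqrt g)$ of them. Lemma~\ref{gates}, with $R$ replaced by $1$, now gives $m\lesssim\sqrt g$. \qed

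\section{Eigenvalues in Short Windows}

For the usual adjacency matrix the norm of $T$ can be bounded, and this makes the argument stable.

\medskip
\noindent
{\em Proof of Theorem~\ref{window}:} For the upper bound, let
$$R=\lfloor\log(1/\epsilon)/(100\log\Delta)\rfloor.$$
We may assume $R\geq1$. Then $n\geq\Delta^{100R}$, so $G$ has two disjoint edges with no edge between them, and $\lambda=\lambda_2\geq1$. Put $W=A/\lambda$. Apply Lemma~\ref{delete} with $\kappa=1$ and $L=2R$, so that $|E|\leq n^{1/4}$. Let $M'$, $T$ and $H$ be the operators on $G-E$, as in Section~\ref{graphs}. The proof of \eqref{trace} gives $\tr H^2\leq n/R$.

Let $x\notin E$ and $B=B(x,R)$. Let $\psi$ be the unit Perron vector of $A$ on $B$, with eigenvalue $\beta\leq\Delta$. Its values at adjacent vertices differ by a factor of at most $\Delta$, so $\psi\geq\Delta^{-2R}|B|^{-1/2}\geq\Delta^{-3R}$. Take a vertex $v\notin B$ adjacent to $B$. The form $\lambda I-A$ is non-negative on $B(x,R+1)$, and in particular on the span of $\psi$ and $\delta_v$. Its determinant there shows that $\lambda(\lambda-\beta)\geq\Delta^{-6R}$. Consequently
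$$0\leq T(x,y)\leq\|(I-W_B)^{-1}\|\leq\Delta^{6R+2}.$$
Each row of $T$ has at most $\Delta^{R+1}$ non-zero entries, so $\|T\|\leq\Delta^{10R}\leq1/(2\epsilon)$.

Write $M'=M_+-M_-$ in terms of its positive and negative parts; $M_-$ has rank at most one. The symmetric matrix $S=I-M_+^{1/2}TM_+^{1/2}$ has the same eigenvalues as $I-TM_+=H-TM_-$. Since $\|M'\|\leq\Delta^2$, we have $\|TM_-\|\leq\Delta^{12R}$ and $\|H\|\leq\Delta^{13R}$. Hence
$$\tr S^2\leq\tr H^2+2\|H\|\,\|TM_-\|+\|TM_-\|^2\leq n/R+3n^{1/4}.$$

Suppose that $A$ has $m$ eigenvalues in $[\lambda-\epsilon,\lambda]$. By interlacing, $M'$ has at least $m-|E|-1$ eigenvalues in $[0,\epsilon]$. On the span of their eigenvectors,
$$\langle Sf,f\rangle\geq(1-\epsilon\|T\|)\|f\|^2\geq\tfrac12\|f\|^2.$$
So $m-|E|-1\leq4\tr S^2$, which gives $m=O_\Delta(n/\log(1/\epsilon))$.

For the lower bound, let $z\in(0,1)$ solve $z^{-2}-z^2=1$, and put $\lambda_*=z+z^{-1}>2$. The path $\mathbb{Z}$ with one leaf attached at $0$ has an eigenfunction $f$ with eigenvalue $\lambda_*$, equal to $z^{|i|}$ at $i$ and to $1/\lambda_*$ at the leaf.

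Let $\ell$ be odd, and let $N=\lfloor n/(\ell+1)\rfloor$. In a path with $n-N$ vertices, mark $N$ consecutive blocks of $\ell$ vertices, and attach a leaf to the middle vertex of each block. This tree has $n$ vertices and degrees at most $3$. The copies of $f$ truncated to the blocks have disjoint supports, and $A-\lambda_*I$ has norm at most $\eta=O(z^{\ell/2})$ on their span. So at least $N$ eigenvalues lie within $\eta$ of $\lambda_*$. Deleting the $N$ middle vertices leaves a union of paths, so at most $N$ eigenvalues exceed $2$.

Choose $\ell\asymp\log(1/\epsilon)$ with $\eta<\min(\epsilon/2,\lambda_*-2)$. Then $[\lambda_2-\epsilon,\lambda_2]$ contains at least $\max(1,N-1)\gtrsim n/\log(1/\epsilon)$ eigenvalues. \qed

\end{document}
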